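\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
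\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Optimal regularity for $p$-harmonic functions]{Optimal regularity for $p$-harmonic functions in every dimension and a scale-invariant Harnack comparison inequality, for $p$ close to $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B65, 35J92; Secondary 35B51, 35J70}
\keywords{$p$-harmonic functions, optimal regularity, $C^{p'}$ conjecture, Harnack comparison inequality}

\begin{abstract}
We prove that there is an absolute constant $p_0>2$ such that, for $2<p<p_0$ and in every dimension, the gradient of a $p$-harmonic function is H\"older continuous with exactly the exponent found by Iwaniec \& Manfredi in the plane. This exponent is optimal. At every critical point the blow-up of the corresponding order is unique and depends on at most two variables.

In the same range of $p$, we deduce the $C^{p'}$-regularity conjecture and a weak Harnack comparison inequality whose constant does not depend on the radius. We also show that $p$-harmonic functions are of class $C^2$ when $p$ is slightly smaller than $2$.
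\end{abstract}

\maketitle

\section{Introduction}

The method of moving planes for $p$-Laplace equations~\cite{dp,ds1} rests on comparison principles, and these are delicate at the critical points of the solutions. The difficulty is most visible in quantitative results. For the Laplacian, Ciraolo, Cozzi, Perugini \& Pollastro~\cite{ccpp} proved the stability of the Gidas-Ni-Nirenberg theorem with a power rate. For $p>2$, Gatti~\cite{gatti} obtained a logarithmic rate by the same method, and traced the loss to the way in which the Harnack comparison inequality degenerates on small balls.

Behind this degeneration lies a basic question of regularity theory: how fast does the gradient of a solution vanish at a critical point? The sharp answer has long been known in the plane. The goal of this paper is to give it in all dimensions, for $p$ in an interval $(2,p_0)$ that does not depend on the dimension, and to remove the degeneration of the Harnack inequality in that interval.

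We discuss the two problems, and the related literature, in separate subsections.

\subsection{Optimal regularity}
Let $n\geq2$ and $p\in(1,+\infty)$. A function is $p$-harmonic if it is a weak solution to
\[
\Delta_pu\coloneqq\dv\big(|\nabla u|^{p-2}\nabla u\big)=0 .
\]
By the works of Ural'ceva~\cite{ural}, Uhlenbeck~\cite{uhl}, DiBenedetto~\cite{dib}, Lewis~\cite{lewis}, and Tolksdorf~\cite{tolk}, such functions are locally of class $C^{1,\alpha}$ for some small $\alpha=\alpha(n,p)>0$. For $n=2$, Iwaniec \& Manfredi~\cite{im} determined the best exponent.

\begin{theorem}[\cite{im}]
Let $n=2$ and $p>2$. Every $p$-harmonic function is locally of class $C^{1,\alpha_p}$, where
\begin{equation}\label{eq:alpha}
\alpha_p\coloneqq\frac{p+\sqrt{p^2+12(p-1)}}{6(p-1)} .
\end{equation}
\end{theorem}

The exponent is attained by a saddle-shaped $p$-harmonic function $U$, homogeneous of degree $1+\alpha_p$, which belongs to the family studied by Aronsson~\cite{aro}. We recall its construction in Section~\ref{sec:prelim}. The proof in~\cite{im} uses quasiregular mappings and the hodograph transform, and does not extend to $n\geq3$. We are not aware of any $p\neq2$ for which the optimal exponent has been found in higher dimension.

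Our first main result says that, for $p$ slightly larger than $2$, additional variables create no worse singularity.

\begin{theorem}\label{th:main}
There is an absolute constant $p_0>2$ such that the following holds for every $n\geq2$ and $p\in(2,p_0)$. If $u$ is bounded and $p$-harmonic in $B_1\subseteq\R^n$, then
\begin{equation}\label{eq:main}
\|u\|_{C^{1,\alpha_p}(B_{1/2})}\leq C(n,p)\,\|u\|_{L^\infty(B_1)} .
\end{equation}
Moreover, if $\nabla u(0)=0$, there exist $a\geq0$ and orthonormal vectors $e,e'\in\R^n$ such that
\begin{equation}\label{eq:blowup}
u(x)=u(0)+a\,U(x\cdot e,x\cdot e')+o\big(|x|^{1+\alpha_p}\big)\quad\mbox{as }x\to0 .
\end{equation}
\end{theorem}

The function $U(x_1,x_2)$ shows that $\alpha_p$ cannot be increased in any dimension.

The $C^{p'}$-regularity conjecture predicts that, for $p>2$, functions with bounded $p$-Laplacian are locally of class $C^{1,1/(p-1)}$. This is the regularity of $|x|^{p/(p-1)}$. In the plane, Lindgren \& Lindqvist~\cite{ll} reached all smaller exponents, and Ara\'ujo, Teixeira \& Urbano~\cite{atu1} proved the conjecture. Partial results in higher dimension can be found in~\cite{atu2}. As observed in~\cite{atu1}, it suffices to know that $p$-harmonic functions are $C^{1,\alpha}$ for some $\alpha>1/(p-1)$. Since $\alpha_p>1/(p-1)$, we obtain the conjecture in our range.

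\begin{corollary}\label{cor:cp}
Let $n\geq2$ and $p\in(2,p_0)$. Every bounded weak solution to $-\Delta_pu=f$ in $B_1$, with $f\in L^\infty(B_1)$, satisfies
\[
\|u\|_{C^{1,\frac1{p-1}}(B_{1/2})}\leq C(n,p)\Big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).
\]
\end{corollary}

Our method also applies on the other side of $p=2$.

\begin{theorem}\label{th:sing}
For every $n\geq2$ there exist $p_1(n)<2$ and $c(n)>0$ such that, for $p\in(p_1(n),2)$, all $p$-harmonic functions in open subsets of $\R^n$ are locally of class $C^{2,\vartheta}$, with $\vartheta=c(n)(2-p)$.
\end{theorem}

Perturbation arguments are known to give $C^{1,\alpha}$ estimates with $\alpha\to1$ as $p\to2$; see Pimentel, Rampasso \& Santos~\cite{prs}. They do not imply the results above, because $\alpha_p$ and $1/(p-1)$ tend to $1$ as well.

Let us describe the proof. We zoom in at a point and follow the Gaussian mean $M$ of the Hessian. To leading order in $p-2$, it solves an explicit ordinary differential equation $M'=(p-2)\cF(M)$. We prove the sharp inequality $\cF(M):M\leq|M|^2/2$, in which equality holds only at planar saddles. Hence the Hessian grows more slowly than that of $U$, unless the solution comes close to a rotated multiple of $U$. In that case we compare the two functions directly, and show that their relative distance is summable over the scales. This gives the exact exponent. We work in $L^{3/2}$, where Hardy's inequality makes the nonlinearity Lipschitz continuous at $U$, although $\nabla U$ vanishes in codimension two. The Gaussian measure makes all the relevant constants independent of $n$.

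The idea of following a quadratic projection of the solution across scales comes from the work of Andersson, Shahgholian \& Weiss~\cite{asw} on an unstable free boundary problem. The splitting into growing, neutral, and decaying Hermite modes is classical in parabolic blow-up analysis; see Filippas \& Kohn~\cite{fk}.

\subsection{The Harnack comparison inequality}
Damascelli \& Sciunzi~\cite{ds2} proved a weak Harnack inequality for the difference of two ordered solutions with positive source, when $p>\frac{2n+2}{n+2}$. This range was recently enlarged by Le~\cite{le}. For $p>2$, Gatti~\cite{gatti} computed the dependence of the constant on the radius $R$ of the ball, and found a bound of the form $(C/R)^{C/R^\mu}$ with $\mu>0$. This bound is responsible for the logarithmic rate in the ball obtained in~\cite{gatti}. For the critical equation in $\R^n$, power rates were later proved by different methods in~\cite{cg,lz}.

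Our second main result gives a constant that is independent of the radius.

\begin{theorem}\label{th:harnack}
Let $n\geq2$ and $p\in(2,p_0)$, or $n=2$ and $p>2$. There is $\eta=\eta(n,p)>0$ with the following property. Let $K\geq1$ and let $u,v\in C^1(B_2)$ be weak solutions to $-\Delta_pu=f$ and $-\Delta_pv=g$ in $B_2$, with
\[
|\nabla u|,\ |\nabla v|,\ |g|\leq K\quad\mbox{and}\quad K^{-1}\leq f\leq K .
\]
Assume that
\begin{equation}\label{eq:osc}
\sup_Bf\leq(1+\eta)\inf_Bf\quad\mbox{for every ball }B\subseteq B_2\mbox{ of radius at most }K^{-1}.
\end{equation}
Then there exist $C,R_0>0$, depending only on $n$, $p$, and $K$, such that
\begin{equation}\label{eq:harnack}
\bigg(\fint_{B_{2R}(x_0)}(v-u)^{1/2}\,dx\bigg)^{2}\leq C\inf_{B_R(x_0)}(v-u)
\end{equation}
whenever $x_0\in B_1$, $R\leq R_0$, and
\[
u\leq v\quad\mbox{and}\quad f-g\leq K(v-u)\quad\mbox{in }B_{5R}(x_0).
\]
\end{theorem}

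Condition~\eqref{eq:osc} holds, for $K$ large, if $f$ is positive and continuous on $\overline{B_2}$. It survives multiplication by a factor close to $1$ in $L^\infty$, which is the perturbation considered in the first part of~\cite{gatti}. Additive errors are covered too. Indeed, if $u-v\leq\mathsf k$ and $f-g\leq K(|v-u|+\mathsf k)$ in $B_{5R}(x_0)$ for some $\mathsf k\geq0$, the theorem applies to $u$ and $v+3\mathsf k$.

\begin{remark}
Our argument is perturbative in $p$. The number $p_0-2$ is small and we have not computed it. In particular, we do not prove the $C^{p'}$ conjecture for all $p>2$, and we do not know whether $\alpha_p$ remains the optimal exponent for $p\geq p_0$ and $n\geq3$. The exponent in Theorem~\ref{th:sing} is not claimed to be optimal.
\end{remark}

\section{Technical tools \& Gaussian estimates}\label{sec:tools}

In Sections~\ref{sec:tools}--\ref{sec:proof}, the letters $C$ and $c$ denote \emph{absolute} positive constants, that is, constants independent of both $n$ and $p$. Any other dependence is displayed. For matrices, $A:B$ is the Hilbert-Schmidt product and $|A|$ is the corresponding norm. For a symmetric matrix $M$ we set $q_M(x)\coloneqq\frac12Mx\cdot x$.

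\subsection{Functional setting and known results}
Let $\gamma$ be the standard Gaussian measure on $\R^n$. We write $\E$ for the integral with respect to $\gamma$ and $\|\cdot\|_\gamma$ for the norm of $L^{3/2}(\gamma)$. The operator $\cL\coloneqq-\Delta+x\cdot\nabla$ has eigenvalue $k$ on the Hermite polynomials of degree $k$. Let $\Pi$ be the projection which removes the Hermite components of degrees $0$, $1$, and $2$.

We use the Gaussian Poincar\'e inequality (applied twice), the decay of the semigroup, and Meyer's inequality, in the forms
\begin{align}
\|\Pi g\|_\gamma&\leq C\|D^2g\|_\gamma,\label{eq:poinc}\\
\|e^{-t\cL}\Pi g\|_\gamma&\leq Ce^{-3t}\|g\|_\gamma\quad\mbox{for }t\geq0,\label{eq:gap}\\
\|\nabla g\|_\gamma+\|D^2g\|_\gamma&\leq C\big(\|\cL g\|_\gamma+\|g\|_\gamma\big).\label{eq:meyer}
\end{align}
All $L^k(\gamma)$ norms, $1\leq k<+\infty$, are equivalent on polynomials of degree at most two. Therefore,
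\begin{equation}\label{eq:moments}
|\E[g\,x]|+|\E[g\,(x\otimes x-I)]|\leq C\|g\|_\gamma,\qquad\big(\E|Mx|^k\big)^{1/k}\leq C(k)|M| .
\end{equation}
For these facts we refer to Sections~1.4 and~1.5 of~\cite{nualart}. Finally, $e^{-t\cL}$ is a symmetric Markov semigroup, so Lamberton's maximal regularity theorem~\cite{lamb} gives
\begin{equation}\label{eq:maxreg}
\int_0^2\|\cL g_t\|_\gamma^{3/2}\,dt\leq C\int_0^2\|(\partial_t+\cL)g_t\|_\gamma^{3/2}\,dt\quad\mbox{if }g_0=0 .
\end{equation}
The constants in \eqref{eq:poinc}--\eqref{eq:maxreg} do not depend on $n$, since these results hold on $\R^{\mathbb N}$ with the product Gaussian measure.

Let $T\geq9$ be an integer, to be fixed in Lemma~\ref{lem:linear}. We define a radial probability measure $\mu$ and a rescaling operator $\cS$ by
\[
\int g\,d\mu\coloneqq\frac1T\int_0^T\E\big[g(e^{-t}x)\big]\,dt,\qquad\cS v(x)\coloneqq e^{2T}v(e^{-T}x).
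\]
We write $\|\cdot\|$ for the norm of $L^{3/2}(\mu)$, and set
\[
\|g\|_*\coloneqq\|g\|+\|g(e^{-T}\cdot)\|,\qquad\tn v\coloneqq\|\nabla v\|+\|D^2v\| .
\]
These quantities do not change if we add variables on which the function does not depend. We call $v$ \emph{admissible} if $v\in W^{2,3/2}_{\rm loc}(\R^n)$ and $\|v\|_{W^{2,3/2}(B_R)}$ grows at most polynomially in $R$. For such $v$ we define
\[
\xi(v)\coloneqq\int\nabla v\,d\mu,\qquad M(v)\coloneqq\int D^2v\,d\mu,\qquad\exc(v)\coloneqq\tn{v-\xi(v)\cdot x-q_{M(v)}} .
\]
The excess $\exc$ is a seminorm which vanishes on polynomials of degree at most two, and
\begin{equation}\label{eq:equiv}
\exc(v)\leq4\tn v,\qquad\tn v\leq|\xi(v)|+2|M(v)|+\exc(v).
\end{equation}
Lastly, we put
\[
\cK g\coloneqq\frac1T\int_0^T\!\!\int_t^{t+T}\E\big[g(e^{-s}x)\,(x\otimes x-I)\big]\,ds\,dt .
\]
By~\eqref{eq:moments}, $|\cK g|\leq C(T)\|g\|_*$. If $g$ is $0$-homogeneous, then $\cK g=T\,\E[g\,(x\otimes x-I)]$.

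\subsection{The linear estimate}

\begin{lemma}\label{lem:linear}
There is an absolute choice of $T$ such that every admissible $v$ satisfies
\begin{gather*}
|\xi(\cS v)-e^T\xi(v)|\leq C\|\Delta v\|_*,\qquad M(\cS v)=M(v)-\cK\Delta v,\\
\exc(\cS v)\leq\tfrac18\exc(v)+C\|\Delta v\|_* .
\end{gather*}
\end{lemma}

\begin{proof}
By approximation, we may assume that $v\in C_c^\infty(\R^n)$. Set $v_t(x)\coloneqq e^{2t}v(e^{-t}x)$ and $f_t\coloneqq\Delta v_t=(\Delta v)(e^{-t}\cdot)$. Since $\partial_tv_t=2v_t-x\cdot\nabla v_t$, we have
\[
\partial_tv_t+(\cL-2)v_t=-f_t,\qquad\int_0^{2T}\|f_t\|_\gamma^{3/2}\,dt\leq T\|\Delta v\|_*^{3/2}.
\]
Let $\xi_t\coloneqq\E[\nabla v_t]=\E[v_t\,x]$, $M_t\coloneqq\E[D^2v_t]=\E[v_t\,(x\otimes x-I)]$, and $R_t\coloneqq\Pi v_t$. Projecting the equation, we get
\begin{equation}\label{eq:modes}
(e^{-t}\xi_t)'=-e^{-t}\E[f_t\,x],\quad M_t'=-\E[f_t\,(x\otimes x-I)],\quad\partial_tR_t+(\cL-2)R_t=-\Pi f_t .
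\end{equation}
The means of $e^{-t}\xi_t$ and $M_t$ over $(0,T)$ are $\xi(v)$ and $M(v)$. Their means over $(T,2T)$ are $e^{-T}\xi(\cS v)$ and $M(\cS v)$. This gives the formula for $M(\cS v)$. By~\eqref{eq:moments} and~\eqref{eq:modes}, the oscillations of $e^{-t}\xi_t$ and $M_t$ on $(0,2T)$ are at most $C(T)\|\Delta v\|_*$, which gives the first estimate.

By~\eqref{eq:poinc}, $\|R_t\|_\gamma\leq C\|D^2v_t-M(v)\|_\gamma$. Hence there is $t_0\in(0,T/2)$ with $\|R_{t_0}\|_\gamma\leq C\exc(v)$, where $C$ does not depend on $T$. Duhamel's formula and~\eqref{eq:gap} yield
\[
\|R_t\|_\gamma\leq Ce^{-T/2}\exc(v)+C(T)\|\Delta v\|_*\quad\mbox{for }t\in[T-1,2T].
\]
For $k=T,\dots,2T-1$, we apply~\eqref{eq:maxreg} on $(k-1,k+1)$ to $\min\{1,t-k+1\}R_t$. Summing over $k$ and using~\eqref{eq:meyer}, we find
\[
\bigg(\frac1T\int_T^{2T}\big(\|\nabla R_t\|_\gamma+\|D^2R_t\|_\gamma\big)^{3/2}dt\bigg)^{2/3}\leq Ce^{-T/2}\exc(v)+C(T)\|\Delta v\|_* .
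\]
Finally, for $t\in(0,T)$,
\[
(\nabla\cS v)(e^{-t}x)=e^{-t}\big(\xi_{T+t}+M_{T+t}\,x+\nabla R_{T+t}\big),\qquad(D^2\cS v)(e^{-t}x)=M_{T+t}+D^2R_{T+t}.
\]
Together with the bounds on the oscillations, this gives $\exc(\cS v)\leq Ce^{-T/2}\exc(v)+C(T)\|\Delta v\|_*$. We choose $T$ so that $Ce^{-T/2}\leq1/8$.
\end{proof}

From now on $T$ is fixed. Write $x'=(x_1,x_2)$. Since $3/2<2$, Hardy's inequality with exponent $3/2$ holds in the unit disc of $\R^2$. Applying it to $|\nabla w|$ and integrating in the remaining variables, we obtain, for every admissible $w$,
\begin{equation}\label{eq:hardy}
\big\|\,|x'|^{-1}\nabla w\,\big\|\leq C\tn w .
\end{equation}

\section{Preliminary results -- Quadratic polynomials and the planar solution}\label{sec:prelim}

Let $\eps\coloneqq p-2$. We set $\Phi(\xi)\coloneqq\xi\otimes\xi/|\xi|^2$ for $\xi\neq0$, $\Phi(0)\coloneqq0$, and
\[
N[v]\coloneqq\Phi(\nabla v):D^2v .
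\]
Note that $|N[v]|\leq|D^2v|$ and $N[\cS v]=N[v](e^{-T}\cdot)$. For $1<p<3$, a $p$-harmonic function $u$ in $B_1$ belongs to $W^{2,2}_{\rm loc}(B_1)$, and $\|u\|_{W^{2,2}(B_{1/2})}\leq C(n,p)\|u\|_{L^\infty(B_1)}$; see~\cite{mw,dpzz}. It is smooth where $\nabla u\neq0$, and $D^2u=0$ a.e.\ where $\nabla u=0$. Therefore,
\begin{equation}\label{eq:nondiv}
\Delta u+\eps N[u]=0\quad\mbox{a.e.}
\end{equation}
For $\xi\neq0$ and $\zeta,\zeta'\in\R^n$, we have
\begin{align}
|\Phi(\xi+\zeta)-\Phi(\xi)|&\leq C\min\{1,|\zeta|/|\xi|\},\label{eq:phi1}\\
|\Phi(\xi+\zeta+\zeta')-\Phi(\xi)-D\Phi(\xi)[\zeta]|&\leq C\big((|\zeta|/|\xi|)^{5/4}+|\zeta'|/|\xi|\big).\label{eq:phi2}
\end{align}
These follow from Taylor's formula if $|\zeta|,|\zeta'|\leq|\xi|/4$, and from $|\Phi|\leq1$ otherwise.

\subsection{Quadratic polynomials}

\begin{lemma}\label{lem:cont}
For every symmetric $M\neq0$ and every admissible $w$,
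\[
\|N[q_M+w]-N[q_M]\|\leq\tn w+C|M|^{2/3}\tn w^{1/3}.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:phi1}, the difference is pointwise at most $|D^2w|+C|M|\,|\nabla w|^{1/3}|Mx|^{-1/3}$. In a basis of eigenvectors, $|Mx|^2/|M|^2$ is a convex combination of the $x_i^2$. By Jensen's inequality, $\E|Mx|^{-3/4}\leq|M|^{-3/4}\,\E|x_1|^{-3/4}$, and the last integral is finite. We conclude by H\"older's inequality.
\end{proof}

For a symmetric $M\neq0$ we define
\[
\cF(M)\coloneqq\E\big[N[q_M]\,(x\otimes x-I)\big],\qquad\Gamma(M)\coloneqq\frac{\cF(M):M}{|M|^2}.
\]
The function $\Gamma$ is even and $0$-homogeneous. By Lemma~\ref{lem:cont} and~\eqref{eq:moments}, it is H\"older continuous on $\{|M|=1\}$, uniformly in $n$. We also introduce the cone of planar saddles
\[
\cP\coloneqq\big\{a\,(e\otimes e-e'\otimes e')\ \big|\ a>0,\ e,e'\mbox{ orthonormal}\big\}.
\]
The next result is the reason why the optimal exponent does not depend on the dimension.

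\begin{proposition}\label{prop:gamma}
Let $M\neq0$ be symmetric.
\begin{enumerate}
\item[(i)] We have $0\leq\Gamma(M)\leq1/2$. Moreover, $\Gamma(M)=0$ if and only if all non-zero eigenvalues of $M$ are equal.
\item[(ii)] For every $\delta>0$ there is $\eta(\delta)>0$, independent of $n$, such that $\Gamma(M)\leq1/2-\eta(\delta)$ whenever $\dist(M,\cP)\geq\delta|M|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $M=\diag(\lambda_1,\dots,\lambda_n)$, with $\lambda_1=1\geq|\lambda_2|\geq\dots\geq|\lambda_n|$. Put $y_i\coloneqq\lambda_i^2x_i^2/|Mx|^2$. Then $N\coloneqq N[q_M]=\sum_i\lambda_iy_i$ and $x_i\partial_iN=2y_i(\lambda_i-N)$. A Gaussian integration by parts gives
\[
|M|^2\Gamma(M)=\sum_i\lambda_i\,\E[x_i\partial_iN]=\sum_{i,j}(\lambda_i-\lambda_j)^2\,\E[y_iy_j].
\]
This proves the lower bound and identifies its equality cases.

For $t>0$, let
\[
z_i(t)\coloneqq\frac{t\lambda_i^2}{1+t\lambda_i^2},\qquad\varpi(t)\coloneqq\prod_i(1+t\lambda_i^2)^{-1/2},\qquad I_i\coloneqq\int_0^\infty\varpi\,z_i'\,dt .
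\]
From $|Mx|^{-4}=\frac14\int_0^\infty te^{-t|Mx|^2/2}\,dt$ we get $\E[y_iy_j]=\frac14\int_0^\infty z_iz_j\varpi\,\frac{dt}t$ for $i\neq j$. For every $k\in\R$,
\[
\sum_{i,j}z_iz_j(\lambda_i-\lambda_j)^2\leq2\sum_iz_i\sum_jz_j(\lambda_j-k)^2,\qquad\mbox{and}\qquad\frac\varpi t\sum_iz_i=-2\varpi' .
\]
Integrating by parts, and using $z_i'\leq z_i/t$ for the second inequality, we deduce
\begin{equation}\label{eq:Ibound}
|M|^2\Gamma(M)\leq\sum_j(\lambda_j-k)^2I_j,\qquad\sum_jI_j\leq2 .
\end{equation}

Let $s\coloneqq(\sum_{j\geq2}\lambda_j^2)^{1/2}$ and $b\coloneqq|\lambda_2|\leq\min\{1,s\}$. Consider the decreasing function
\[
\psi(\sigma)\coloneqq\int_0^\infty(1+t)^{-5/2}(1+\sigma^2t)^{-1/2}\,dt=\frac{2(1+2\sigma)}{3(1+\sigma)^2},
\]
where the integral is computed with the substitution $r^2=(1+\sigma^2t)/(1+t)$. Since $\prod_{j\geq2}(1+t\lambda_j^2)\geq1+ts^2$, we have $I_1\leq\psi(s)$. For $j\geq2$ with $\lambda_j\neq0$, we keep only the first and the $j$-th factor of $\varpi$ and get $I_j\leq\psi(1/|\lambda_j|)$. Thus, for $k\geq0$ and $j\geq2$,
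\[
(\lambda_j^2+2k|\lambda_j|)\,I_j\leq\lambda_j^2\,G_k(|\lambda_j|),\qquad\mbox{where }G_k(\sigma)\coloneqq\frac{2(\sigma+2k)(\sigma+2)}{3(1+\sigma)^2}.
\]
As $G_k'(\sigma)=\frac43\big(1-k(3+\sigma)\big)(1+\sigma)^{-3}$, the function $G_k$ is strictly increasing on $[0,1]$ if $k\leq1/4$. We choose $k\coloneqq(1-s)_+/4$ in~\eqref{eq:Ibound} and obtain
\[
\Gamma(M)\leq\Theta(s,b)\coloneqq\frac{(1-2k)\psi(s)+s^2G_k(b)+2k^2}{1+s^2}.
\]
If $s\geq1$, then $k=0$, and $\Theta(s,b)\leq1/2$ because $\psi(1)=G_0(1)=1/2$. If $s\leq1$, a direct computation gives
\[
\Theta(s,b)\leq\Theta(s,s)=\frac12-\frac{(1-s)^2}{24(1+s^2)} .
\]
This proves (i). It also shows that the continuous function $\Theta$ equals $1/2$ only at $s=b=1$.

To prove (ii), take a sequence of matrices of arbitrary sizes, normalized as above, along which $\Gamma\to1/2$. By~\eqref{eq:Ibound} with $k=0$ we have $\Gamma\leq2/(1+s^2)$, so $s$ stays bounded. Hence $(s,b)\to(1,1)$, and the distance of $M$ from the pair of matrices $\diag(1,\pm1,0,\dots,0)$ tends to zero. Since $\Gamma$ vanishes at $\diag(1,1,0,\dots,0)$ and is uniformly continuous, the sign is eventually negative. Therefore $\dist(M,\cP)\to0$.
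\end{proof}

Let $P=a(e\otimes e-e'\otimes e')\in\cP$. We say that a symmetric matrix $Z$ is \emph{transversal} to $P$ if $Ze=\zeta e$ and $Ze'=\zeta e'$ for some $\zeta\in\R$. If $M$ has simple extreme eigenvalues $\lambda_{\max}$ and $\lambda_{\min}$, with unit eigenvectors $e$ and $e'$, its nearest point in $\cP$ is
\[
\pi(M)\coloneqq\tfrac12(\lambda_{\max}-\lambda_{\min})(e\otimes e-e'\otimes e'),
\]
and $M-\pi(M)$ is transversal to $\pi(M)$. If $Z$ is transversal to $P$, $E$ is symmetric, and $|Z|+|E|\leq|P|/10$, then
\begin{equation}\label{eq:proj}
|\pi(P+Z+E)-P|\leq C|E| .
\end{equation}
Indeed, $\pi(P+Z)=P$. For $t\in[0,1]$, each extreme eigenvalue of $P+Z+tE$ is simple and at distance at least $|P|/2$ from the rest of the spectrum. So the $t$-derivatives of these eigenvalues and of their unit eigenvectors are bounded by $|E|$ and $2|E|/|P|$, respectively.

\subsection{The planar solution}
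In this subsection $\eps>0$ is smaller than an absolute constant, and $\alpha\coloneqq\alpha_p$. By~\eqref{eq:alpha}, $\tau\coloneqq1/\alpha$ is the positive root of
\begin{equation}\label{eq:tau}
\tau(\tau+1)+(p-1)(\tau-3)=0 .
\end{equation}
In particular, $1<\tau<p-1$ and $\alpha=1-\eps/2+O(\eps^2)$. We may assume that $\alpha\geq3/4$.

Let $H(\xi)\coloneqq\frac12|\xi|^{\tau-1}(\xi_1^2-\xi_2^2)$ for $\xi\in\R^2$. The map $\nabla H$ is $\tau$-homogeneous, and it converges smoothly on the unit circle to $(\xi_1,-\xi_2)$ as $\eps\to0$. Hence it is a diffeomorphism of $\R^2\setminus\{0\}$. We define $U(0)\coloneqq0$ and
\[
U(x')\coloneqq x'\cdot\xi-H(\xi),\quad\mbox{where }x'=\nabla H(\xi).
\]
Then $U$ is $(1+\alpha)$-homogeneous, $\nabla U(x')=\xi$, and $D^2U(x')=D^2H(\xi)^{-1}$. With $\nu=\xi/|\xi|$, equation~\eqref{eq:nondiv} for $U$ is equivalent to $H_{\nu\nu}+(p-1)H_{\nu^\perp\nu^\perp}=0$, which reduces to~\eqref{eq:tau}. As $U\in C^1(\R^2)$, it is $p$-harmonic in the whole plane.

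The function $U$ is even in each variable and changes sign under the rotation by $\pi/2$. It converges smoothly on the unit circle to $\frac12(x_1^2-x_2^2)$ as $\eps\to0$. We multiply it by a constant, which tends to $1$, so that $M(U)=\diag(1,-1)$. For $P=a(e\otimes e-e'\otimes e')\in\cP$ we set $U_P(x)\coloneqq a\,U(x\cdot e,x\cdot e')$. Then
\begin{equation}\label{eq:UP}
\xi(U_P)=0,\quad M(U_P)=P,\quad\cS U_P=U_{\Lambda P},\quad\Lambda\coloneqq e^{(1-\alpha)T}=1+\tfrac12\eps T+O(\eps^2).
\end{equation}
In coordinates where $e=e_1$ and $e'=e_2$, we have
\begin{equation}\label{eq:Ubounds}
|\nabla U_P|\geq c|P||x'|^\alpha,\qquad|D^kU_P|\leq C|P||x'|^{1+\alpha-k}\quad\mbox{for }k=1,2,3 .
\end{equation}

\begin{lemma}\label{lem:U}
For $P,P'\in\cP$ we have $\tn{U_P-U_{P'}}\leq C|P-P'|$. Moreover, $\exc(U_P)/|P|\to0$ as $\eps\to0$, uniformly in $n$ and $P$.
\end{lemma}

\begin{proof}
The functions involved depend on at most four variables, so we may take $n=4$. The second claim follows from~\eqref{eq:equiv}, since $\tn{U_P-q_P}/|P|\to0$ by dominated convergence. As $\tn{U_P}\leq C|P|$, it suffices to prove the first claim when $|P|=|P'|=1$ and $|P-P'|$ is small. The set $\cP\cap\{|P|=1\}$ is a compact orbit of the orthogonal group. Hence $U_{P'}(x)=U_P(e^{\Omega}x)$ for an antisymmetric $\Omega$ with $|\Omega|\leq C|P-P'|$. Differentiating $U_P(e^{t\Omega}x)$ in $t$, we get
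\[
\tn{U_P-U_{P'}}\leq C|\Omega|\sum_{k=1}^3\big\|(1+|x|)\,D^kU_P\big\| .
\]
The sum is bounded by~\eqref{eq:Ubounds}, because $\frac32(2-\alpha)\leq\frac{15}8<2$.
\end{proof}

The next lemma shows that $N$ is Lipschitz continuous at $U_P$. It also shows that transversal quadratic perturbations have no first-order effect on the mean Hessian.

\begin{lemma}\label{lem:nearU}
Let $P\in\cP$ and let $w$ be admissible.
\begin{enumerate}
\item[(i)] We have $\|N[U_P+w]-N[U_P]\|\leq C\tn w$.
\item[(ii)] Let $Z$ be transversal to $P$, with $|Z|\leq|P|$. There is a bounded $0$-homogeneous function $h$, determined by $Z$ and $P/|P|$, such that $\cK h=0$ and
\[
\|N[U_P+q_Z+w]-N[U_P]-h\|\leq C\big(\tn w+|Z|^{5/4}|P|^{-1/4}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the coordinates of~\eqref{eq:Ubounds}. By~\eqref{eq:phi1} and~\eqref{eq:Ubounds},
\[
|N[U_P+w]-N[U_P]|\leq|D^2w|+C|x'|^{-1}|\nabla w| ,
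\]
so (i) follows from~\eqref{eq:hardy}.

For (ii), we set $h\coloneqq\Phi(\nabla U_P):Z+D\Phi(\nabla U_P)[Zx]:D^2U_P$. Let $\nu\coloneqq\nabla U/|\nabla U|$, and let $\zeta$ be the eigenvalue of $Z$ on the $x'$-plane. Since $\nu$ and $D^2U\nu$ lie in this plane,
\[
h=\zeta+2\zeta\,\frac{D^2U\nu\cdot\big(x'-(x'\cdot\nu)\nu\big)}{|\nabla U|}.
\]
This is a $0$-homogeneous function of $x'$ alone. It does not change if $U$ is replaced by $-U$, so it is invariant under the rotation by $\pi/2$. Hence $\E[h\,(x\otimes x-I)]$ vanishes outside the $x'$-block, and that block is a multiple of the identity. Its trace is $\E[h]\,\E[|x'|^2-2]=0$. Thus $\cK h=0$.

Put $t\coloneqq|Zx|/|\nabla U_P|$ and $t'\coloneqq|\nabla w|/|\nabla U_P|$. By~\eqref{eq:phi1} and~\eqref{eq:phi2}, the function to be estimated is pointwise at most
\[
|D^2w|+C|Z|\big(t^{1/4}+t'\big)+C|D^2U_P|\big(t^{5/4}+t'\big).
\]
By~\eqref{eq:Ubounds} and $|Z|\leq|P|$, this is bounded by
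\[
|D^2w|+C\Big(1+\frac1{|x'|}\Big)|\nabla w|+C\Big(|Z|+\frac{|Zx|}{|x'|}\Big)\Big(\frac{|Zx|}{|P||x'|^\alpha}\Big)^{1/4}.
\]
The first two terms are controlled by~\eqref{eq:hardy}. For the last one we use H\"older's inequality, \eqref{eq:moments}, and the fact that $|x'|^{-5/4}\in L^k(\mu)$ for every $k<8/5$.
\end{proof}

\section{Proof of Theorem~\ref{th:main} and Theorem~\ref{th:sing}}\label{sec:proof}

Let $u$ be $p$-harmonic in $B_1$, with $|u|\leq1$. We prove decay estimates at the origin. By translation and scaling, they then hold at every point of $B_{1/2}$. We assume that $\eps=p-2\neq0$ and that $|\eps|$ is small. In Steps~1--5, all smallness conditions on $|\eps|$ are absolute.

\subsection*{Step 1. The basic recursion}
Let $v\coloneqq\chi u$, where $\chi\in C_c^\infty(B_{1/2})$ equals $1$ in $B_{1/4}$. By~\eqref{eq:nondiv}, the function $F\coloneqq\Delta v+\eps N[v]$ is supported in $\overline{B_{1/2}}\setminus B_{1/4}$, and $\|F\|_{L^2(\R^n)}\leq C(n,p)$. We set $v_j\coloneqq\cS^jv$ and $F_j\coloneqq F(e^{-jT}\cdot)$, so that
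\begin{equation}\label{eq:vj}
\Delta v_j=-\eps N[v_j]+F_j .
\end{equation}
On the support of $F_j$, the density of $\mu$ is at most $C(n)\exp(-e^{2jT}/32)$. Hence there is $j_0=j_0(n,p)\geq1$ such that
\begin{equation}\label{eq:Fj}
\|F_j\|_*\leq|\eps|\,8^{-j}\quad\mbox{for }j\geq j_0 .
\end{equation}
For $j\geq j_0$, we define
\[
\ell_j\coloneqq|\xi(v_j)|,\quad M_j\coloneqq M(v_j),\quad r_j\coloneqq\exc(v_j)+8^{-j},\quad\sigma_j\coloneqq|M_j|+r_j .
\]
Note that $\sigma_{j_0}\leq C(n,p)$. By~\eqref{eq:vj} and~\eqref{eq:Fj}, $\|\Delta v_j\|_*\leq|\eps|(\sigma_j+\sigma_{j+1})$. By Lemma~\ref{lem:linear}, $\sigma_{j+1}\leq\sigma_j+C\|\Delta v_j\|_*$. It follows that $\|\Delta v_j\|_*\leq3|\eps|\sigma_j$. Using Lemma~\ref{lem:linear} again, we find an absolute $C_0\geq1$ such that, with $\kappa\coloneqq4C_0|\eps|$,
\begin{equation}\label{eq:rec}
|\ell_{j+1}-e^T\ell_j|\leq\tfrac\kappa4\sigma_j,\qquad|M_{j+1}-M_j|\leq\tfrac\kappa4\sigma_j,\qquad r_{j+1}\leq\tfrac18r_j+\tfrac\kappa4\sigma_j .
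\end{equation}
We may assume that $\kappa\leq1/4$. Then~\eqref{eq:rec} gives $\sigma_{j+1}\leq2\sigma_j$, as well as the following implications.
\begin{enumerate}
\item[(a)] If $\ell_j\geq\kappa\sigma_j$, then $\ell_{j+1}\geq7\ell_j$. So $\ell_{j+1}/\sigma_{j+1}\geq3\ell_j/\sigma_j$.
\item[(b)] If $r_j>\kappa\sigma_j$, then $\sigma_{j+1}\leq\sigma_j-\frac78r_j+\frac\kappa2\sigma_j\leq(1-|\eps|)\sigma_j$.
\item[(c)] If $r_j\leq\kappa\sigma_j$, then $\sigma_{j+1}\geq\sigma_j/2$. So $r_{j+1}\leq\frac38\kappa\sigma_j\leq\kappa\sigma_{j+1}$.
\end{enumerate}

Let $J$ be the first index $j\geq j_0$ with $\ell_j\geq\kappa\sigma_j$, and set $J\coloneqq+\infty$ if there is none. Let $j_1$ be the first index in $[j_0,J)$ with $r_j\leq\kappa\sigma_j$, and set $j_1\coloneqq J$ if there is none. By (b) and (c),
\begin{alignat}{2}
&\sigma_{j+1}\leq(1-|\eps|)\sigma_j&\quad&\mbox{for }j_0\leq j<j_1,\label{eq:stage0}\\
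&\ell_j+r_j\leq C|\eps||M_j|\quad\mbox{and}\quad\sigma_j\leq2|M_j|&&\mbox{for }j_1\leq j<J .\label{eq:neutral}
\end{alignat}

\subsection*{Step 2. The evolution of the mean Hessian}
Let $j_1\leq j<J$ and $w\coloneqq v_j-q_{M_j}$. Then $\cS w=v_{j+1}-q_{M_j}$. By~\eqref{eq:equiv}, \eqref{eq:rec}, and~\eqref{eq:neutral}, we have $\tn w+\tn{\cS w}\leq C|\eps||M_j|$. Applying Lemma~\ref{lem:cont} to $w$ and to $\cS w$, we get
\[
\|N[v_j]-N[q_{M_j}]\|_*\leq C|\eps|^{1/3}|M_j| .
\]
Moreover, $\|F_j\|_*\leq|\eps|r_j\leq C\eps^2|M_j|$. Lemma~\ref{lem:linear} and~\eqref{eq:vj} now yield
\[
|M_{j+1}-M_j-\eps T\cF(M_j)|\leq C|\eps|^{4/3}|M_j| .
\]
Since $|\cF(M)|\leq C|M|$, we conclude that
\begin{equation}\label{eq:ode}
|M_{j+1}|\leq\big(1+\eps T\,\Gamma(M_j)+C|\eps|^{4/3}\big)|M_j|\quad\mbox{for }j_1\leq j<J .
\end{equation}

\subsection*{Step 3. Comparison with the planar solution}
Here we assume that $\eps>0$, and we prove that
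\begin{equation}\label{eq:growth}
\sigma_j\leq C(n,p)\,\Lambda^j\quad\mbox{for }j_0\leq j<J .
\end{equation}
Let $\theta\in(0,1/4)$ be a small absolute constant, to be chosen below, and let $\delta\coloneqq\theta^4$. In this step the constants $C$ do not depend on $\theta$, and $\eps$ is small in terms of $\theta$.

Let $j_2$ be the first index in $[j_1,J)$ with $\dist(M_j,\cP)<\delta|M_j|$, and set $j_2\coloneqq J$ if there is none. By Proposition~\ref{prop:gamma}, \eqref{eq:UP}, and~\eqref{eq:ode},
\begin{equation}\label{eq:stage1}
|M_{j+1}|\leq\big(\Lambda-\eps\,\eta(\delta)\big)|M_j|\quad\mbox{for }j_1\leq j<j_2 .
\end{equation}
Together with~\eqref{eq:stage0}, this proves~\eqref{eq:growth} up to the index $j_2$. We may therefore assume that $j_2<J$.

For $j_2\leq j<J$, we set
\begin{gather*}
P_j\coloneqq\pi(M_j),\qquad Z_j\coloneqq M_j-P_j,\qquad w_j\coloneqq v_j-U_{P_j},\qquad\rho_j\coloneqq\exc(w_j)+8^{-j},\\
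d_j\coloneqq\ell_j+|Z_j|+\rho_j,\qquad\omega_j\coloneqq\frac{|Z_j|+\theta\rho_j}{|P_j|},\qquad\hat\ell_j\coloneqq\frac{\ell_j}{|P_j|}.
\end{gather*}
We show by induction that these quantities are well defined and that $\omega_j\leq2\delta$. For $j=j_2$ this holds because $|Z_j|\leq\frac32\delta|P_j|$, while $\rho_j/|P_j|$ tends to zero with $\eps$, by~\eqref{eq:neutral} and Lemma~\ref{lem:U}.

Assume that $\omega_j\leq2\delta$ and $j+1<J$. By~\eqref{eq:neutral},
\begin{equation}\label{eq:small}
\hat\ell_j\leq C\eps,\qquad d_j\leq\big(\hat\ell_j+\omega_j/\theta\big)|P_j|\leq\theta|P_j| .
\end{equation}
By~\eqref{eq:UP}, $\xi(w_j)=\xi(v_j)$, $M(w_j)=Z_j$, and $\cS w_j=v_{j+1}-U_{\Lambda P_j}$. Since $U_{P_j}$ is $p$-harmonic,
\begin{equation}\label{eq:wj}
\Delta w_j=-\eps\big(N[U_{P_j}+w_j]-N[U_{P_j}]\big)+F_j .
\end{equation}
Lemma~\ref{lem:nearU}(i) and Lemma~\ref{lem:linear} give
\[
\|\Delta w_j\|_*\leq C\eps\big(\tn{w_j}+\tn{\cS w_j}+8^{-j}\big)\leq C\eps\big(d_j+\|\Delta w_j\|_*\big).
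\]
Hence $\|\Delta w_j\|_*\leq C\eps d_j$. Applying Lemma~\ref{lem:linear} to $w_j$, we obtain
\begin{equation}\label{eq:wrec}
|\ell_{j+1}-e^T\ell_j|\leq C\eps d_j,\qquad M_{j+1}=\Lambda P_j+Z_j+E_j,\qquad\exc(\cS w_j)\leq\tfrac18\exc(w_j)+C\eps d_j,
\end{equation}
where $E_j\coloneqq-\cK\Delta w_j$ satisfies $|E_j|\leq C\eps d_j$.

We need a better bound for $E_j$. Let $w'\coloneqq w_j-q_{Z_j}$. By~\eqref{eq:equiv} and~\eqref{eq:wrec},
\[
\tn{w'}+\tn{\cS w'}\leq C(\ell_j+\rho_j+\eps d_j).
\]
We apply Lemma~\ref{lem:nearU}(ii) to $(P_j,Z_j,w')$ and to $(\Lambda P_j,Z_j,\cS w')$. The function $h$ is the same in both cases, and $\cK h=0$. Since $(|Z_j|/|P_j|)^{1/4}\leq2\theta$ and $\eps\leq\theta$, from~\eqref{eq:wj} we deduce
\begin{equation}\label{eq:Ej}
|E_j|\leq C\eps\big(\ell_j+\rho_j+\theta|Z_j|\big).
\end{equation}

By~\eqref{eq:proj}, $P_{j+1}$ is well defined and
\begin{equation}\label{eq:Pj}
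|P_{j+1}-\Lambda P_j|\leq C\eps d_j .
\end{equation}
As $P_{j+1}$ is the point of $\cP$ nearest to $M_{j+1}$, we have $|Z_{j+1}|\leq|Z_j|+|E_j|$. By~\eqref{eq:wrec}, \eqref{eq:Pj}, and Lemma~\ref{lem:U}, we also have $\rho_{j+1}\leq\frac18\rho_j+C\eps d_j$. Combining these bounds with~\eqref{eq:Ej}, we get
\[
|Z_{j+1}|+\theta\rho_{j+1}\leq(1+C\theta\eps)|Z_j|+\big(\tfrac\theta8+C\eps\big)\rho_j+C\eps\ell_j .
\]
Since $T\geq9$, we have $\Lambda\geq1+3\eps$. So~\eqref{eq:small} and~\eqref{eq:Pj} give $|P_{j+1}|\geq(1+3\eps-C\theta\eps)|P_j|$. We now fix $\theta$ so that $C\theta\leq1/2$ in the last two estimates. Then, for $\eps$ small,
\[
|Z_{j+1}|+\theta\rho_{j+1}\leq\big(1+\tfrac\eps2\big)\big(|Z_j|+\theta\rho_j\big)+C\eps\ell_j,\qquad(1+2\eps)|P_j|\leq|P_{j+1}|\leq\tfrac32|P_j| .
\]
We divide by $|P_{j+1}|$ here and in the first estimate of~\eqref{eq:wrec}, and arrive at
\begin{equation}\label{eq:hyp}
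\omega_{j+1}\leq(1-\eps)\omega_j+C\eps\hat\ell_j,\qquad\hat\ell_{j+1}\geq4\hat\ell_j-C\eps\,\omega_j/\theta .
\end{equation}
Since $\hat\ell_j\leq C\eps$, the first inequality gives $\omega_{j+1}\leq2\delta$. This completes the induction.

Fix $k\in(j_2,J)$, and let $X$ and $Y$ be the sums of $\hat\ell_j$ and $\omega_j$, respectively, over $j_2\leq j<k$. Summing~\eqref{eq:hyp}, we find
\[
\eps Y\leq2\delta+C\eps X,\qquad3X\leq\hat\ell_k+C\eps Y/\theta .
\]
As $\hat\ell_k\leq1$ and $\eps$ is small, it follows that $X+Y\leq C/\eps$, uniformly in $k$. Therefore,
\begin{equation}\label{eq:sum}
\eps\sum_{j_2\leq j<J}\frac{d_j}{|P_j|}\leq\frac C\theta .
\end{equation}
By~\eqref{eq:Pj} and~\eqref{eq:sum}, $|P_j|\leq e^{C/\theta}\Lambda^{j-j_2}|P_{j_2}|$ for $j_2\leq j<J$. Since $\sigma_j\leq3|P_j|$, this proves~\eqref{eq:growth}.

\subsection*{Step 4. Reaching the non-degenerate scale}
In this step $\eps$ has either sign, and we assume that $J<+\infty$. Let $L=L(n,p)$ be large. By (a), there is an index $J'$ such that
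\[
\ell_{J'}\geq L\sigma_{J'},\qquad J\leq J'\leq J+C(n,p).
\]
The function $\tilde v\coloneqq(v_{J'}-\fint_{B_2}v_{J'})/\ell_{J'}$ is $p$-harmonic in $B_2$, where the density of $\mu$ is at least $c(n)$. With $e\coloneqq\xi(v_{J'})/\ell_{J'}$, the Poincar\'e inequality gives
\[
\|\tilde v-e\cdot x\|_{L^{3/2}(B_2)}\leq C(n)\,\sigma_{J'}/\ell_{J'}\leq C(n)/L .
\]
By local boundedness and the classical interior H\"older estimate for the gradient, we can fix $L$ so that $|\nabla\tilde v-e|\leq1/2$ in $B_{3/2}$. There $\tilde v$ is smooth, with interior bounds depending only on $n$ and $p$. Moreover, $\tilde v-e\cdot x$ solves the linear non-divergence equation with coefficient matrix $I+\eps\Phi(\nabla\tilde v)$. Schauder estimates yield
\begin{equation}\label{eq:smooth}
\|D^2v_{J'}\|_{C^1(B_1)}\leq C(n,p)\,\sigma_{J'} .
\end{equation}
In particular, we have shown that $\nabla u(0)\neq0$ if $J<+\infty$. When $J=+\infty$, we set $J'\coloneqq+\infty$.

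\subsection*{Step 5. Conclusion of the proof of Theorem~\ref{th:main}}
Let $\eps>0$ and $R_j\coloneqq e^{-jT}$, so that $\Lambda^j=R_j^{\alpha_p-1}$. Since $\sigma_{j+1}\leq2\sigma_j$, estimate~\eqref{eq:growth} holds for all indices $j\in[j_0,J']$, with a larger constant. For these indices,
\[
\fint_{B_{R_j}}\big|\nabla u-R_j\,\xi(v_j)\big|\,dx\leq C(n)R_j\sigma_j\leq C(n,p)R_j^{\alpha_p}.
\]
If $J'<+\infty$ and $R\leq R_{J'}$, then by~\eqref{eq:smooth} the oscillation of $\nabla u$ on $B_R$ is at most $C(n,p)R\,\sigma_{J'}\leq C(n,p)R^{\alpha_p}$. Thus the mean oscillation of $\nabla u$ on $B_R$ is at most $C(n,p)R^{\alpha_p}$ for every $R\leq1/2$. Campanato's theorem gives~\eqref{eq:main}.

Suppose now that $\nabla u(0)=0$, so that $J=+\infty$. If $j_2=+\infty$, then~\eqref{eq:stage0}, \eqref{eq:neutral}, and~\eqref{eq:stage1} give $\Lambda^{-j}\sigma_j\to0$. As $\ell_j<\kappa\sigma_j$, we get $\tn{\Lambda^{-j}v_j}\to0$. If $j_2<+\infty$, then~\eqref{eq:Pj} and~\eqref{eq:sum} show that $\Lambda^{-j}P_j$ converges to some $P\in\cP$, and that $\Lambda^{-j}d_j\to0$. By Lemma~\ref{lem:U}, $\tn{\Lambda^{-j}v_j-U_P}\to0$. In both cases, the functions
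\[
\Lambda^{-j}\big(v_j-v_j(0)\big)=R_j^{-1-\alpha_p}\big(u(R_j\,\cdot)-u(0)\big)
\]
are bounded in $C^{1,\alpha_p}(B_1)$ by~\eqref{eq:main}. Hence they converge uniformly in $B_1$, to $0$ or to $U_P$, respectively. This proves~\eqref{eq:blowup}.\qed

\subsection*{Step 6. Conclusion of the proof of Theorem~\ref{th:sing}}
Let $\eps<0$. For $j_1\leq j<J$ we have
\[
|\tr M_j|\leq\|\Delta v_j\|\leq3|\eps|\sigma_j\leq|M_j|/2 .
\]
If $\Gamma(M)=0$, then $|\tr M|\geq|M|$ by Proposition~\ref{prop:gamma}(i). By compactness, it follows that $\Gamma(M_j)\geq c(n)>0$. Therefore, if $|\eps|$ is small in terms of $n$, estimates~\eqref{eq:stage0} and~\eqref{eq:ode} give $\sigma_j\leq C(n,p)R_j^{\vartheta}$ for $j_0\leq j\leq J'$, with $\vartheta=c(n)|\eps|<1$. For these indices,
\[
\fint_{B_{R_j}}|D^2u|\,dx\leq C(n)\sigma_j\leq C(n,p)R_j^{\vartheta}.
\]
If $J'<+\infty$ and $R\leq R_{J'}$, then by~\eqref{eq:smooth} the oscillation of $D^2u$ on $B_R$ is at most $C(n,p)\sigma_{J'}R/R_{J'}\leq C(n,p)R^\vartheta$. We conclude by applying Campanato's theorem to $D^2u$.\qed

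\section{Proof of Theorem~\ref{th:harnack}}

In this section, constants depend only on $n$, $p$, and $K$. We put
\[
\beta\coloneqq\frac1{p-1},\qquad V\coloneqq|\nabla u|^{p-2}\nabla u,\qquad G\coloneqq|\nabla u|+|\nabla v|,\qquad\rho\coloneqq G^{p-2}.
\]
By Corollary~\ref{cor:cp}, which is proved in Appendix~\ref{ap:cp}, or by~\cite{atu1} if $n=2$, we have
\begin{equation}\label{eq:Gholder}
[G]_{C^{0,\beta}(B_{3/2})}\leq C .
\end{equation}
We will use this to show that $\rho$ is a Muckenhoupt weight.

\subsection*{Step 1. Summability of the inverse weight}
Let $B$ be a ball of radius $R\leq R_1\coloneqq1/(8K)$ centered in $B_{5/4}$, and let $2B$ be the concentric ball of radius $2R$. We claim that
\begin{equation}\label{eq:inverse}
\fint_B|\nabla u|^{2-p}\,dx\leq CR^{-2}\sup_{2B}|\nabla u|^p .
\end{equation}
This is a variant of an estimate in~\cite{ds1} in which $f$ is not differentiated.

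By Cianchi \& Maz'ya~\cite[Theorem~2.1]{cm}, $V\in W^{1,2}_{\rm loc}$. Thus $f=-\dv V\leq\sqrt n\,|DV|$ a.e., and in particular $V\neq0$ a.e. Where $V\neq0$, let $\nu\coloneqq V/|V|$. Then $DV=aS$, where $a\coloneqq I+(p-2)\nu\otimes\nu$ and the matrix $S\coloneqq|\nabla u|^{p-2}D^2u$ is symmetric. In an orthonormal basis containing $\nu$, the matrix $a$ is diagonal and $\tr(DV^2)=\sum_{i,j}a_{ii}a_{jj}S_{ij}^2$. Consequently,
\begin{equation}\label{eq:trace}
\tr(DV^2)\geq(p-1)^{-2}|DV|^2,\qquad0\leq DV^2\nu\cdot\nu\leq\tr(DV^2).
\end{equation}

Let $r\coloneqq\frac{p-2}{p-1}<1$, $\delta>0$, and $\Psi\coloneqq\max\{|V|,\delta\}^{-r}$. For a non-negative $\varphi\in C_c^\infty(2B)$, set $Y\coloneqq\varphi^2\Psi V$. With $f_0\coloneqq\inf_{2B}f$, integration by parts gives
\[
\int\tr(DV\,DY)\,dx=\int\dv V\dv Y\,dx=\int(f_0-f)\dv Y\,dx .
\]
By~\eqref{eq:osc}, $|f-f_0|\leq\eta\sqrt n\,|DV|$ in $2B$. Using~\eqref{eq:trace} on the left-hand side, we obtain, for $\eta\leq1$,
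\[
\Big(\frac{1-r}{(p-1)^2}-C(n)\eta\Big)\int\varphi^2\Psi|DV|^2\,dx\leq C(n)\int\varphi\,\Psi|DV||V||\nabla\varphi|\,dx .
\]
We fix $\eta=\eta(n,p)$ so that the coefficient on the left is positive. By the Cauchy-Schwarz inequality and the bound $\sqrt n\,|DV|\geq1/K$, it follows that
\[
\int\varphi^2\Psi\,dx\leq C\int|V|^{2-r}|\nabla\varphi|^2\,dx .
\]
We choose a standard cut-off function $\varphi$ and let $\delta\to0$. This gives~\eqref{eq:inverse}.

\subsection*{Step 2. The Muckenhoupt condition}
For $B$ as above, we claim that
\begin{equation}\label{eq:A2}
\sup_B\rho\ \fint_B\rho^{-1}\,dx\leq C .
\end{equation}
If $\inf_BG\geq R^\beta$, then $\sup_BG\leq C\inf_BG$ by~\eqref{eq:Gholder}, and~\eqref{eq:A2} follows. Otherwise, \eqref{eq:Gholder} gives $\sup_{2B}G\leq CR^\beta$. By~\eqref{eq:inverse}, the left-hand side of~\eqref{eq:A2} is then at most $CR^{(p-2)\beta+p\beta-2}=C$. This is the point where the exact exponent $\beta=1/(p-1)$ is needed.

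Let $R_0\coloneqq R_1/(10\sqrt n)$, and let $Q$ be a cube of side $10R_0$ centered at $x_0$. By~\eqref{eq:A2}, $\rho$ satisfies the $A_2$ condition on all subcubes of $Q$. We extend $\rho$ from $Q$ to $\R^n$ by successive even reflections, and then to $\R^{n+1}$ independently of the last variable. The result is an $A_2$ weight with controlled constant.

\subsection*{Step 3. Conclusion}
Let $R\leq R_0$ and $w\coloneqq v-u$. In $B_{5R}(x_0)$ we have $w\geq0$ and
\[
\dv(A\nabla w)=f-g\leq Kw .
\]
Here $A$ is the mean of the Jacobian of $\xi\mapsto|\xi|^{p-2}\xi$ over the segment from $\nabla u$ to $\nabla v$. It is symmetric, with eigenvalues between $c\rho$ and $C\rho$.

We remove the zero-order term by adding a variable. In $B_{5R}(x_0)\times(1,3)$, let
\[
W(x,y)\coloneqq y\,w(x),\qquad\mathbf A\coloneqq\begin{pmatrix}A&3K^2V\\-3K^2V^{\mathsf T}&\rho\end{pmatrix}.
\]
Since $\dv V=-f$, we have, in the weak sense,
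\[
\dv(\mathbf A\nabla W)=y\dv(A\nabla w)-3K^2fw\leq0 .
\]
Moreover, $\mathbf A\zeta\cdot\zeta\geq c\rho|\zeta|^2$, and $|\mathbf A|\leq C\rho$ because $|V|\leq K\rho$.

For such operators, with $\rho\in A_2$, the weighted theory of Fabes, Kenig \& Serapioni~\cite{fks} applies. In the form given in~\cite[Theorem~3.59 and Chapter~15]{hkm}, it states that a non-negative supersolution $W$ in a ball $2\mathbf B$ satisfies
\[
\int_{\mathbf B}W\rho\leq C\inf_{\mathbf B}W\int_{\mathbf B}\rho ,
\]
where $C$ depends only on the dimension, the $A_2$ constant, and the ellipticity ratio. By the Cauchy-Schwarz inequality and the $A_2$ condition, this implies $\big(\fint_{\mathbf B}W^{1/2}\big)^2\leq C\inf_{\mathbf B}W$. We take for $\mathbf B$ the ball of radius $5R/2$ centered at $(x_0,2)$. It contains $B_{2R}(x_0)\times(2-R,2+R)$, and~\eqref{eq:harnack} follows.\qed

\appendix
\section{Proof of Corollary~\ref{cor:cp}}\label{ap:cp}

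The passage from $p$-harmonic functions to bounded sources is due to Ara\'ujo, Teixeira \& Urbano~\cite{atu1}. We include a short proof. Constants depend only on $n$ and $p$, and $\beta\coloneqq1/(p-1)<\alpha_p$.

By Theorem~\ref{th:main}, there is $\theta\in(0,1/2)$ such that every $p$-harmonic $h$ with $|\nabla h|\leq1$ in $B_1$ satisfies $|\nabla h-\nabla h(0)|\leq\theta^\beta/4$ in $B_\theta$. The estimates of~\cite{dib,tolk} give compactness in $C^1_{\rm loc}$. Hence there is $\delta>0$ such that
\begin{equation}\label{eq:approx}
|\nabla u|\leq1\mbox{ and }|\Delta_pu|\leq\delta\mbox{ in }B_1\quad\Longrightarrow\quad|\nabla u-\nabla u(0)|\leq\theta^\beta/2\mbox{ in }B_\theta .
\end{equation}
By translation, scaling, and the interior gradient bound, it suffices to prove that
\begin{equation}\label{eq:point}
|\nabla u(x)-\nabla u(0)|\leq C|x|^\beta\quad\mbox{in }B_1
\end{equation}
for every $u$ satisfying the hypotheses of~\eqref{eq:approx}.

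The functions $u_j\coloneqq\theta^{-j(1+\beta)}u(\theta^j\cdot)$ satisfy $|\Delta_pu_j|\leq\delta$ in $B_1$. Let $k$ be the first index with $|\nabla u_k(0)|>\theta^\beta/2$, and set $k\coloneqq+\infty$ if there is none. By~\eqref{eq:approx} and induction, $|\nabla u_j|\leq1$ in $B_1$ for all $j\leq k$. This gives~\eqref{eq:point} if $k=+\infty$.

If $k<+\infty$, then $|\nabla u_k|\geq\theta^\beta/4$ in a ball $B_{2r}$, with $r=r(n,p)>0$. There $u_k$ solves a uniformly elliptic equation in non-divergence form, with H\"older continuous coefficients and bounded right-hand side. Calder\'on-Zygmund estimates give $[\nabla u_k]_{C^{0,\beta}(B_r)}\leq C$. This proves~\eqref{eq:point} for $|x|\leq r\theta^k$. For $|x|\geq r\theta^k$, it follows from the bounds on $\nabla u_j$ with $j\leq k$.\qed

\end{document}
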